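\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{Defi}{Definition}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}{Corollary}[Thm]
\newtheorem{remark}{Remark}

\def\R{\mathbb R}
\def\T{\mathbb T}
\def\var{\varepsilon}
\def\cT{\mathcal T}
\def\cU{\mathcal U}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cR{\mathcal R}
\newcommand{\jap}[1]{\langle #1\rangle}

\begin{document}
\title[Weak-strong uniqueness without cut-off]{Weak-strong uniqueness for renormalized solutions of the non cut-off Boltzmann and Landau equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a renormalized solution with defect measure of the spatially inhomogeneous Boltzmann equation without cut-off, or of the Landau equation, coincides with the regular solution having the same datum for as long as the latter exists. The result covers all inverse power laws, including the Coulomb interaction. No bound on the density of the renormalized solution is assumed. The proof combines an estimate of the collision operator, uniform in the grazing collision limit, with a renormalization at the level of the regular solution, for which the defect measure has a favourable sign. It gives a stability inequality in $L^1$ with the same uniformity. We deduce that renormalized solutions of the screened Coulomb Boltzmann equation approach a smooth solution of the Landau equation at the rate of the inverse Coulomb logarithm, and that this rate is exact.

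\bigskip
\noindent
{\bf Key words}~ Boltzmann equation, Landau equation, renormalized solutions, defect measure, weak-strong uniqueness, grazing collision limit.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the uniqueness of weak solutions to the collisional equations of rarefied gases and plasmas,
\begin{equation}\label{kinetic}
\partial_t f+v\cdot\nabla_x f+F[f]\cdot\nabla_v f=Q(f,f),\qquad x\in\Omega,\quad v\in\R^3 .
\end{equation}
Here $\Omega$ is $\T^3$ or $\R^3$, and $F[f]=W*_x\int f\,dv$ with $W\in L^1(\Omega;\R^3)$. A neutral gas corresponds to $W=0$. On the torus the Poisson force is allowed.

The operator $Q$ is either the Boltzmann operator
\begin{equation}\label{QB}
Q_B(h,f)=\int_{\R^3}dv_*\int_{S^2}d\sigma\,B(|v-v_*|,\theta)\,(h'_*f'-h_*f),
\end{equation}
where
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=v+v_*-v',\qquad
\cos\theta=\frac{v-v_*}{|v-v_*|}\cdot\sigma ,
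\]
or the Landau operator
\begin{equation}\label{QL}
Q_L(h,f)=\nabla_v\cdot\int_{\R^3}dv_*\,a(v-v_*)\,[h_*\nabla f-f(\nabla h)_*],
\end{equation}
where
\[
a(z)=\Psi(|z|)\Big(I-\frac{z\otimes z}{|z|^2}\Big),\qquad
\Psi(r)=\Psi(1)\,r^{\gamma+2},\quad \Psi(1)>0,\quad -3\le\gamma\le0 .
\]
As usual $B$ is symmetrized, so that $0<\theta\le\pi/2$. For long-range forces it is not integrable at $\theta=0$.

For general data of finite mass, energy and entropy, the available global solutions are the renormalized ones. They were constructed by DiPerna and Lions \cite{DL} under the cut-off assumption. Lions \cite{Lions} then proved, again with cut-off and by an $L^1$ argument, that they agree with a strong solution whenever there is one. Some condition of this kind appears to be necessary, since a recent preprint \cite{OA} exhibits two renormalized solutions for hard spheres with the same datum.

Without cut-off the notion of solution is weaker. The solutions of Villani \cite{V96} for the Landau equation, and of Alexandre and Villani \cite{AV1},\cite{AV2} for both equations, satisfy the renormalized equation only as an inequality, complemented by the conservation of mass. The difference between the two sides is the \emph{defect measure}. A construction without defect measure has been announced for hard potentials \cite{LN}. To our knowledge, it has remained open whether the solutions of \cite{V96},\cite{AV1},\cite{AV2} agree with the classical ones, even for smooth data close to a Maxwellian.

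The known uniqueness theorems do not reach this class. In the inhomogeneous case they require both solutions to satisfy bounds which are uniform in $x$, see for instance \cite{AMUXY},\cite{HST2}. The $L^1$ estimates of Desvillettes and Mouhot \cite{DM}, the coupling arguments of \cite{FM},\cite{Fo}, and Tabary's weak-strong theorem in relative entropy \cite{Ta} concern homogeneous solutions, whose density is constant. For a renormalized solution the density is not known to be square integrable, and $Q(f,f)$ is not known to be a distribution.

Our starting point is an idea used by Pareschi, Toscani and Villani \cite{PTV} to prove the consistency of a spectral method. One averages over the azimuth before integrating over the deflection angle. The operator is then bounded by the $L^1$ norm of one argument and two derivatives of the other, with a constant controlled by the momentum transfer. We use this bound for stability. If $f$ is renormalized, $g$ is regular and $u=g-f$, then formally
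\[
Q(g,g)-Q(f,f)=Q(f,u)+Q(u,g).
\]
In the last term all derivatives fall on $g$. The operator $Q(f,\cdot)$ preserves sign and mass, so it should not increase $\int u_+$, however large $f$ may be. Since $u_+$ is a convex nonincreasing function of $f$, an inequality for $f$ is enough to justify this. The conservation laws then control the negative part of $u$.

The main results, Theorems \ref{th:stab} and \ref{th:landau}, give the following.
\begin{itemize}
\item Weak-strong uniqueness for all inverse power laws, for hard spheres, and for the Landau equation with $-3\le\gamma\le0$.
\item Vanishing of the defect measure as long as a regular solution exists.
\item Stability in $L^1$, uniformly as collisions become grazing.
\item The exact rate of the Landau approximation for renormalized solutions.
\end{itemize}
Concerning the last point, the convergence in \cite{AV2} is obtained by compactness, along subsequences and without a rate. Logarithmic rates were known for smooth solutions which are homogeneous \cite{HY} or close to equilibrium \cite{HZ}.

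The paper is arranged as follows. Section 2 fixes the kernels and the notions of solution. The estimate of the collision operator is proved in Section 3, and the inequality for $(g-f)_+$ in Section 4. Section 5 contains the stability theorem and Section 6 the grazing collision limit. We close with some comments in Section 7.

\section{Background on kernels and solutions}

We write $\jap v=(1+|v|^2)^{1/2}$ and denote by $L^1_s$ the space $L^1$ with weight $\jap v^s$. Primes refer to post-collisional values, and derivatives of functions of one variable are denoted by dots. We put $c_\theta=\cos(\theta/2)$ and $s_\theta=\sin(\theta/2)$.

Let $B(r,\theta)\ge0$ be measurable, and continuous in $r>0$. Its momentum transfer is
\[
M(r)=2\pi\int_0^{\pi/2}B(r,\theta)(1-\cos\theta)\sin\theta\,d\theta .
\]
We need two variants of this quantity. Set
\[
B^*(r,\theta)=\sup_{1\le\lambda\le1/c_\theta}B(\lambda r,\theta),\qquad
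\tilde p(r,\theta)=r(1+r)\theta^2,\qquad p=\min(1,\tilde p),
\]
\[
N(r)=\int_0^{\pi/2}B^*p\,\sin\theta\,d\theta,\qquad
\tilde N(r)=\int_0^{\pi/2}B^*\tilde p\,\sin\theta\,d\theta .
\]
We also need the radial distribution of the cancellation lemma \cite{ADVW},\cite{AV1},
\begin{equation}\label{S}
S=\nabla_z\cdot\Big(\frac z{|z|^3}\,G(|z|)\Big),\qquad
G(\rho)=2\pi\int_0^{\pi/2}\sin\theta\int_\rho^{\rho/c_\theta}B(r,\theta)\,r^2\,dr\,d\theta .
\end{equation}
It is well defined if $N(|z|)$ is locally integrable, because $G(\rho)\le C\rho^2N(\rho)$ on bounded intervals. For the Landau operator we put
\[
b=\nabla\cdot a=-2\Psi\frac z{|z|^2},\qquad S=-\nabla\cdot b,\qquad
M=\frac{8\Psi}{r^2},\qquad N=\tilde N=\Big(1+\frac1r\Big)\Psi .
\]

\begin{Defi}\label{def:kernel}
The operator $Q$ has growth $\kappa\in[0,2]$, with constant $K$, if $S$ is a locally finite measure and
\begin{equation}\label{growth}
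\int_{|z-z_0|\le1}\big(N(|z|)\,dz+d|S|(z)\big)\le K\jap{z_0}^\kappa\qquad\text{for all }z_0\in\R^3 .
\end{equation}
It is soft if \eqref{growth} holds with $\kappa=2$ and $\tilde N$ in place of $N$.
\end{Defi}

Suppose that $B\sin\theta=r^\gamma\zeta(\theta)$, with $\gamma\ge-3$ and $\zeta(\theta)\le C\theta^{-1-\nu}$, $0<\nu<2$. Then $N(r)\le Cr^{\gamma+1}$ for $r\le1$ and $N(r)\le Cr^{\gamma+\nu}$ for $r\ge1$. Moreover $S$ is a multiple of $|z|^\gamma$, or of the Dirac mass if $\gamma=-3$. So the growth is $(\gamma+\nu)_+$ whenever $\gamma+\nu\le2$, and the operator is soft if $\gamma\le0$. An inverse power force of exponent $s>2$ gives $\gamma+\nu=(s-3)/(s-1)<1$. Hard spheres have growth $1$. The Landau operator is soft and has growth $(\gamma+2)_+$. From now on $Q$ always has some growth $\kappa\le2$.

For a fixed collision partner $v_*=w$ we define, in the Boltzmann and Landau cases respectively,
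\begin{align*}
T_w\psi(v)&=\int_0^{\pi/2}d\theta\,\sin\theta\,B(|v-w|,\theta)\int_0^{2\pi}d\phi\,[\psi(v')-\psi(v)],\\
T_w\psi(v)&=a(v-w):\nabla^2\psi(v)+2b(v-w)\cdot\nabla\psi(v),
\end{align*}
where $\phi$ is the azimuth of $\sigma$ around $v-w$. With $\cT_h=\int h(w)T_w\,dw$, the meaning of \eqref{QB} and \eqref{QL} is
\[
\int Q(h,g)\,\psi\,dv=\int g\,\cT_h\psi\,dv .
\]
For $f\ge0$, $\psi\ge0$ and $\beta$ concave we introduce, in the two cases, the nonnegative quantities
\begin{align*}
\cD_\beta(\psi)&=\int dw\,f(w)\int dv\,d\sigma\,B\,\psi'\,\big[\beta(f')+\dot\beta(f')(f-f')-\beta(f)\big],\\
\cD_\beta(\psi)&=-\int dv\,\psi\,\ddot\beta(f)\,(a*f)\nabla_vf\cdot\nabla_vf .
\end{align*}
In the Landau case it is understood that $f/(1+f)\in H^1_{\rm loc}(\R^3_v)$ for almost every $(t,x)$. This is implicit in the finiteness of $\cD_\beta$, since $a*f$ is positive definite, locally uniformly in $v$, unless $f(t,x,\cdot)=0$. Finally let
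\[
D_f=\partial_t+v\cdot\nabla_x+F[f]\cdot\nabla_v .
\]

\begin{Defi}\label{def:ren}
A nonnegative $f\in L^\infty(0,T;L^1_2(\Omega\times\R^3))$, continuous on $[0,T]$ with values in distributions, is a renormalized solution with defect measure if its mass is constant, $f(t)\to f_0$ in $L^1$ as $t\to0$, and
\begin{equation}\label{ren}
-\int\beta(f)D_f\psi\ \ge\ \int\big[f\dot\beta(f)-\beta(f)\big](S*f)\,\psi+\int\beta(f)\,\cT_f\psi+\int\cD_\beta(\psi)\,dx\,dt
\end{equation}
for all $0\le\psi\in C^\infty_c((0,T)\times\Omega\times\R^3)$ and all bounded $\beta\in C^2([0,\infty))$ such that $\beta(0)=0$, $0<\dot\beta(s)\le C/(1+s)$ and $\ddot\beta<0$.
\end{Defi}

\begin{remark}
\rm
The right-hand side of \eqref{ren} is the decomposition of $\dot\beta(f)Q(f,f)$ used in \cite{AV1},\cite{AV2}. Its first two terms are finite by Proposition \ref{pr:est} below. DiPerna--Lions solutions satisfy \eqref{ren} with equality. The solutions constructed in these works satisfy the entropy inequality, which together with weak continuity and strict convexity gives $f(t)\to f_0$ in $L^1$. We make no other use of the entropy.
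\end{remark}

For a function of $v$ we write
\[
[\psi]=\sup_v\,\jap v^8\big(|\psi|+|\nabla\psi|+|\nabla^2\psi|\big).
\]

\begin{Defi}\label{def:reg}
A real function $g\in C([0,T];L^1_2(\Omega\times\R^3))$ is regular, with residual $\cR\in L^1((0,T)\times\Omega\times\R^3)$, if its mass is constant, the functions $g$, $\nabla_vg$, $\nabla_v^2g$ are continuous on $(0,T)\times\Omega\times\R^3$,
\[
m(t)=\sup_x\,[g(t,x,\cdot)]\quad\text{belongs to }L^1(0,T),
\]
and $D_gg=Q(g,g)+\cR$ in distributions. It is a regular solution if moreover $g\ge0$ and $\cR=0$.
\end{Defi}

No lower bound on $g$ and no derivative in $x$ are required, and $m$ may be unbounded near $t=0$.

\section{Uniform estimate of the collision operator}

Besides $T_w$ we shall use the operator obtained by freezing $v'$ instead of $v$. In the two cases it is
\begin{align*}
U_w\psi(y)&=\int_0^{\pi/2}d\theta\,\frac{\sin\theta}{c_\theta^3}\,B\Big(\frac{|y-w|}{c_\theta},\theta\Big)\int_0^{2\pi}d\phi\,\Big[\psi\Big(y+|y-w|\frac{s_\theta}{c_\theta}\,n_\phi\Big)-\psi(y)\Big],\\
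U_w\psi(y)&=a(y-w):\nabla^2\psi(y),
\end{align*}
where $n_\phi$ runs over the unit circle orthogonal to $y-w$. We put $\cU_h=\int h(w)U_w\,dw$. A superscript $n$ means that $B$ is replaced by $\min(B,n)$.

The next statement is an $L^1$ version of the estimate in \cite[Section 5]{PTV}. Bounds for $T_w$ by the momentum transfer are also basic in \cite{AV1}, and the splitting \eqref{split} is that of \cite{ADVW},\cite{Si}.

\begin{Prop}\label{pr:est}
There is a universal constant $C$ such that
\begin{equation}\label{TU}
\int\big(|T_w\psi|+|U_w\psi|\big)\,dv+\int|\psi(w+z)|\,d|S|(z)\le CK[\psi]\jap w^\kappa .
\end{equation}
The functions $T^n_w\psi$, $U^n_w\psi$ obey the same bound and converge in $L^1$ to $T_w\psi$, $U_w\psi$. If $h\in L^1_\kappa(\R^3)$ and $[g]<\infty$, then
\begin{equation}\label{split}
Q(h,g)=(S*h)\,g+\cU_hg,\qquad\|Q(h,g)\|_{L^1}\le CK[g]\,\|h\|_{L^1_\kappa}.
\end{equation}
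If $Q$ is soft, then also
\begin{equation}\label{weighted}
\|Q(h,g)\|_{L^1_2}\le CK[g]\,\|h\|_{L^1_2}.
\end{equation}
\end{Prop}

\begin{proof}
Covering $\R^3$ by unit balls and using $\kappa\le2$, we get from \eqref{growth}
\begin{equation}\label{balls}
\int\jap{w+z}^{-6}\big(N(|z|)\,dz+d|S|(z)\big)\le CK\jap w^\kappa .
\end{equation}
The same holds with $\tilde N$ and $\kappa=2$ in the soft case. This bounds the terms containing $S$. It also gives all the bounds for the Landau operator, for which the identity in \eqref{split} is an integration by parts.

Consider the Boltzmann operator, fix $w$, and let $r=|v-w|$ and $dJ=B(r,\theta)\,dv\,d\sigma$. The triangle $w,v',v$ has a right angle at $v'$. Hence we may write
\[
v'-w=rc_\theta\,Oe_1,\qquad v-v'=rs_\theta\,Oe_2,\qquad O\in SO(3),
\]
and by rotation invariance
\begin{equation}\label{J}
dJ=8\pi^2B(r,\theta)\,r^2dr\,\sin\theta\,d\theta\,dO,
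\end{equation}
where $dO$ is the Haar probability measure. Integrating $\psi(v')-\psi(v)$ against $J$ at fixed $v$ gives $T_w\psi(v)$. By \eqref{J}, integrating $\psi(v)-\psi(v')$ at fixed $v'$ gives $U_w\psi(v')$.

Let $v_\lambda=v'+\lambda(v-v')$, $0\le\lambda\le1$. Then $|v_\lambda-w|=qr$, where $q=(c_\theta^2+\lambda^2s_\theta^2)^{1/2}\in[c_\theta,1]$. For $\varphi\ge0$, \eqref{J} yields
\begin{equation}\label{change}
\begin{aligned}
\int\varphi(v_\lambda)\,p\,dJ&=2\pi\int dz\,\varphi(w+z)\int_0^{\pi/2}q^{-3}(pB)\Big(\frac{|z|}q,\theta\Big)\sin\theta\,d\theta\\
&\le C\int\varphi(w+z)N(|z|)\,dz .
\end{aligned}
\end{equation}
The same is true with $\tilde p$ and $\tilde N$.

At fixed $v$ and $\theta$, the azimuthal mean of $v'-v$ is $-s_\theta^2(v-w)$. At fixed $v'$ and $\theta$, the azimuthal mean of $v-v'$ is zero. Where $\tilde p\le1$ we use these facts in Taylor's formula, and elsewhere we bound the two values of $\psi$ separately. In both operators, the absolute value of the integral in $\phi$ is then at most the integral in $\phi$ of
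\begin{equation}\label{taylor}
Cp\,\Big(|\psi(v)|+|\psi(v')|+|\nabla\psi(v)|+\int_0^1|\nabla^2\psi(v_\lambda)|\,d\lambda\Big).
\end{equation}
Now \eqref{change} and \eqref{balls} give \eqref{TU}. The truncation multiplies $B$ by a factor in $[0,1]$ which does not depend on $\phi$ and tends to $1$. The statements on $T_w^n$ and $U_w^n$ thus follow by dominated convergence.

If $\tilde p\le1$ then $|v-v'|\le1$, so that $\jap{v'}\le C\jap{v_\lambda}$. If $\tilde p>1$ then $\jap{v'}^2\le C\tilde p\,\jap v^2$. The same argument, with $\tilde p$ in place of $p$, therefore gives $\|U_w\psi\|_{L^1_2}\le CK[\psi]\jap w^2$ in the soft case.

It remains to prove the identity in \eqref{split}. Let $\psi\in C^2_c$, and let $\bar\psi(\rho)$ be its mean on the sphere of centre $w$ and radius $\rho$. By \eqref{J} and \eqref{S},
\begin{equation}\label{cancel}
\begin{aligned}
\int T_w\psi\,dv&=8\pi^2\iint B\,[\bar\psi(rc_\theta)-\bar\psi(r)]\,r^2\sin\theta\,dr\,d\theta\\
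&=-4\pi\int_0^\infty G\,\frac{d\bar\psi}{d\rho}\,d\rho=\int\psi(w+z)\,dS(z).
\end{aligned}
\end{equation}
We integrate $g(\psi'-\psi)=(g'\psi'-g\psi)+\psi'(g-g')$ against $J^n$, let $n\to\infty$, and apply \eqref{cancel} to $g\psi$. This gives
\[
\int g\,T_w\psi\,dv=\int(g\psi)(w+z)\,dS(z)+\int\psi\,U_wg\,dv .
\]
Multiplying by $h(w)$ and integrating, we obtain \eqref{split} and \eqref{weighted}.
\end{proof}

The equality of the two ends of \eqref{cancel} holds for the Landau operator as well. For both operators, the same expansion at fixed $v$ gives the pointwise bounds
\begin{equation}\label{point}
|T_w\psi(v)|\le CN(r)\|\psi\|_{W^{2,\infty}},\qquad
|T_w\psi(v)|\le C\tilde N(r)\big(|\nabla\psi(v)|+\|\nabla^2\psi\|_\infty\big).
\end{equation}

\section{Comparison with a regular function}

Let $f$ and $g$ be as in Definitions \ref{def:ren} and \ref{def:reg}, and put $u=g-f$. By \eqref{split}, the equation for $g$ can be written with the coefficients of $f$:
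\begin{equation}\label{eqg}
D_fg=(S*f)\,g+\cU_fg+\cE,\qquad\cE=Q(u,g)-F[u]\cdot\nabla_vg+\cR .
\end{equation}
Every term on the right is integrable in $(t,x,v)$. We shall derive an inequality of Kato type for $u_+$.

\subsection{Renormalization at a variable level}
In \eqref{ren} the function $\beta$ cannot depend on $(t,x,v)$. In the manner of Kruzhkov \cite{Kr}, we renormalize at a constant level $k$ and use the test function to force $k$ close to $g$.

First we enlarge the range of \eqref{ren} in three ways.
\begin{itemize}
\item[i)] It holds for concave nondecreasing $\beta\in C^2$ which vanish at $0$ and are constant for large arguments. Indeed, apply it to $\beta(s)+\var s/(1+s)$, discard the nonnegative contribution of the second term to $\cD$, and let $\var\to0$.
\item[ii)] The condition $\beta(0)=0$ can be dropped. Adding a constant to $\beta$ changes neither side, since $\int D_f\psi=0$ and, by \eqref{cancel}, $\int\cT_f\psi=\int(S*f)\psi$.
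\item[iii)] It is enough that $\psi\ge0$ have compact support, that $\psi$, $\nabla_v\psi$, $\nabla_v^2\psi$ be continuous, and that $(\partial_t+v\cdot\nabla_x)\psi\in L^1$. Indeed, mollify first in $x$ and then in $(t,v)$. We pass to the limit using \eqref{TU}, the boundedness of $\beta(f)$ and $f\dot\beta(f)$, and Fatou's lemma for $\cD_\beta$.
\end{itemize}

Fix $\delta>0$. Let $j$ be smooth and convex, with $j=0$ on $(-\infty,0]$ and slope $1$ on $[\delta,\infty)$. Let $\eta$ be a smooth probability density supported in $[-\delta,0]$. The function $H(s)=\int j(s+y)\eta(y)\,dy$ is convex and satisfies
\begin{equation}\label{H}
0\le\dot H\le1,\qquad0\le s_+-H(s)\le2\delta,\qquad0\le s\dot H(s)-H(s)\le2\delta .
\end{equation}
It vanishes on $(-\infty,0]$, and
\[
\int j(k-s_1)\,\eta(k-s_2)\,dk=H(s_2-s_1).
\]

Given $0\le\chi\in C_c^\infty((0,T)\times\Omega\times\R^3)$, we use \eqref{ren} with
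\[
\beta_k(s)=-j(k-s),\qquad\psi_k=\chi\,\eta(k-g),\qquad k\in\R .
\]
These are admissible by i)--iii), and $\psi_k=0$ for $k$ outside a bounded interval. Integration in $k$ gives
\begin{multline*}
\int\big(H(u)D_f\chi+\chi\dot H(u)D_fg\big)\ \ge\ \int\chi\,(S*f)\big(f\dot H(u)+H(u)\big)\\
+\int dk\Big(\int\beta_k(f)\,\cT_f\psi_k+\int\cD_{\beta_k}(\psi_k)\,dx\,dt\Big).
\end{multline*}
In particular the last term is finite. Inserting \eqref{eqg}, we find
\begin{equation}\label{pre}
-\int H(u)D_f\chi\le\int\chi\dot H(u)\,\cE+\int\chi\,(S*f)\big(u\dot H(u)-H(u)\big)+\int I\,dx\,dt,
\end{equation}
where
\[
I(t,x)=\int\chi\dot H(u)\,\cU_fg\,dv-\iint\beta_k(f)\,\cT_f\psi_k\,dv\,dk-\int\cD_{\beta_k}(\psi_k)\,dk .
\]
We claim that for almost every $(t,x)$
\begin{equation}\label{claim}
I\le\int H(u)\,\cT_f\chi\,dv .
\end{equation}
To prove it we fix $(t,x)$ such that $m(t)<\infty$, $f(t,x,\cdot)\in L^1_2$, and $I$ is finite.

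\subsection{The Boltzmann operator}
Let $I^n$ be the expression $I$ with $\min(B,n)$ in place of $B$, the functions $f$ and $g$ being unchanged. Its first two terms converge by Proposition \ref{pr:est}, and the third by monotone convergence. Thus $I^n\to I$.

For the bounded kernel all the integrals converge absolutely, and we can carry out the integration in $k$. We obtain $I^n=\int dw\,f(w)\int X\,dJ^n$, with
\begin{align*}
X={}&\chi'\dot H(u')(g-g')+\big[\chi'H(g'-f)-\chi H(u)\big]\\
&-\chi'\big[H(g'-f)-H(u')+\dot H(u')(f-f')\big].
\end{align*}
The mixed terms $H(g'-f)$ cancel. By the convexity of $H$,
\[
X=\chi'\big[H(u')+\dot H(u')(u-u')\big]-\chi H(u)\le(\chi'-\chi)H(u).
\]
Hence $I^n\le\int H(u)\,\cT_f^n\chi\,dv$. Since $0\le H(u)\le|g|$ is bounded, Proposition \ref{pr:est} lets us pass to the limit, and \eqref{claim} follows.

\subsection{The Landau operator}
Put $\bar a=a*f$ and $\bar b=b*f$. The integration in $k$ gives
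\begin{align*}
-\int\beta_k(f)\,\cT_f\psi_k\,dk={}&H(u)\,\cT_f\chi+\chi\dot H(u)\big(\bar a:\nabla^2g+2\bar b\cdot\nabla g\big)\\
&+2\dot H(u)\,\bar a\nabla g\cdot\nabla\chi+\chi\ddot H(u)\,\bar a\nabla g\cdot\nabla g,
\end{align*}
while $\int\cD_{\beta_k}(\psi_k)\,dk=\int\chi\ddot H(u)\,\bar a\nabla f\cdot\nabla f\,dv$. Therefore
\begin{multline*}
I-\int H(u)\,\cT_f\chi\,dv=2\int\dot H(u)\,\nabla\cdot(\chi\bar a\nabla g)\,dv\\
+\int\chi\ddot H(u)\big(\bar a\nabla g\cdot\nabla g-\bar a\nabla f\cdot\nabla f\big)\,dv .
\end{multline*}
Since $a\in L^2_{\rm loc}$ and $b\in L^1_{\rm loc}$, both with at most quadratic growth, the compactly supported field $\chi\bar a\nabla g$ is in $L^2$ and its divergence is in $L^1$. For $L>\sup_v|g|$ we have $\dot H(u)=\dot H(g-\min(f,L))$, which belongs to $H^1_{\rm loc}\cap L^\infty$. We may thus integrate by parts, as one sees by mollifying $\dot H(u)$. The result is
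\[
I-\int H(u)\,\cT_f\chi\,dv=-\int\chi\ddot H(u)\,\bar a(\nabla g-\nabla f)\cdot(\nabla g-\nabla f)\,dv\le0,
\]
which is \eqref{claim}.

\medskip
We now insert \eqref{claim} in \eqref{pre} and let $\delta\to0$. The functions $D_f\chi$, $\cT_f\chi$ and $\chi\,(S*f)$ are integrable, so the limit follows from \eqref{H}. For both operators we have obtained the following result.

\begin{Prop}\label{pr:kato}
Let $f$ be a renormalized solution with defect measure, let $g$ be regular, and let $\cE$ be given by \eqref{eqg}. Then, for all $0\le\chi\in C_c^\infty((0,T)\times\Omega\times\R^3)$,
\[
-\int(g-f)_+\,D_f\chi\le\int(g-f)_+\,\cT_f\chi+\int\chi\,|\cE| .
\]
\end{Prop}

\section{Uniform stability and weak-strong uniqueness}

When the growth is positive we shall use the energy, in the form
\begin{equation}\label{energy}
W=0,\qquad\int f(t)|v|^2\le\int f_0|v|^2,\qquad\int g(t)|v|^2=\int g_0|v|^2 .
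\end{equation}
The inequality for $f$ is satisfied by the solutions constructed in \cite{DL},\cite{V96},\cite{AV1}. All norms are now taken in $(x,v)$.

\begin{Thm}\label{th:stab}
Let $f$ be a renormalized solution with defect measure of \eqref{kinetic}, and let $g$ be regular with residual $\cR$. The following holds for all $t\in[0,T]$, with a universal constant $C$.
\begin{itemize}
\item[(a)] If $Q$ has growth $0$, then
\[
\|f(t)-g(t)\|_{L^1}\le\Big(\|f_0-g_0\|_{L^1}+2\int_0^t\|\cR\|_{L^1}\Big)\exp\Big(C(K+\|W\|_{L^1})\int_0^tm\Big).
\]
\item[(b)] If $Q$ is soft and \eqref{energy} holds, then
\[
\|f(t)-g(t)\|_{L^1_2}\le\Big(\|f_0-g_0\|_{L^1_2}+2\int_0^t\|\cR\|_{L^1_2}\Big)\exp\Big(CK\int_0^tm\Big).
\]
\item[(c)] Let $Q$ have growth $\kappa\in(0,2]$, let \eqref{energy} hold, and suppose that $\int|g(t)|e^{\alpha\jap v^\kappa}\le A_0$ on $[0,T]$ for some $\alpha>0$. There are $\vartheta,\delta_0>0$, depending only on $K,\kappa,\alpha,A_0$ and $\int_0^Tm$, such that
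\[
\|f_0-g_0\|_{L^1_2}+2\int_0^T\|\cR\|_{L^1}\le\delta\le\delta_0
\quad\Longrightarrow\quad\|f(t)-g(t)\|_{L^1}\le2\delta^\vartheta .
\]
\end{itemize}
\end{Thm}

\begin{proof}
Let $\omega=1$ in cases (a) and (c), and $\omega=\jap v^2$ in case (b). We use repeatedly that
\begin{equation}\label{dom}
0\le u_+\le|g|\le m(t)\jap v^{-8}.
\end{equation}
In Proposition \ref{pr:kato} take $\chi=\varphi(t)\,\chi_0(x/L)\,\chi_0(v/R)\,\omega(v)$, where $\chi_0$ is a cut-off function equal to $1$ near the origin. The factor in $x$ is omitted on the torus. On $\R^3$ we first let $L\to\infty$; the term containing its gradient is $O(1/L)$.

Next let $R\to\infty$. The force term, present only when $\omega=1$, is $O(1/R)$ by \eqref{dom}. For fixed $v,w$ and large $R$ we have $T_w(\omega\chi_0(\cdot/R))(v)=T_w\omega(v)$. By \eqref{point}, the left-hand side is bounded for all $R\ge1$ by $CN(|v-w|)$ if $\omega=1$, and by $C\jap v\tilde N(|v-w|)$ otherwise. Dominated convergence applies thanks to \eqref{dom} and \eqref{balls}.

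Finally, $\int u_+(t)\omega\to\int u_+(0)\omega$ as $t\to0$, because $u(t)\to u(0)$ in $L^1$, $u_+\le|g|$, and $g$ is continuous in $L^1_2$. Thus for almost every $t$
\[
\int u_+(t)\,\omega\le\int u_+(0)\,\omega+\int_0^t\Big(\int u_+\cT_f\omega+\int|\cE|\,\omega\Big).
\]
The conservation of mass, together with \eqref{energy} in case (b), gives $\int u(t)\omega\ge\int u(0)\omega$. Since $|u|=2u_+-u$, we conclude that
\begin{equation}\label{main}
\int|u(t)|\,\omega\le\int|u(0)|\,\omega+2\int_0^t\Big(\int u_+\cT_f\omega+\int|\cE|\,\omega\Big).
\end{equation}
It suffices to prove the three bounds for almost every $t$. They extend to all $t$ by weak continuity and lower semicontinuity of the norms.

\smallskip
(a) Here $\cT_f\omega=0$, and by \eqref{split}
\[
\|\cE\|_{L^1}\le C(K+\|W\|_{L^1})\,m\,\|u\|_{L^1}+\|\cR\|_{L^1}.
\]
Gronwall's lemma applied to \eqref{main} gives the result.

\smallskip
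(b) By \eqref{weighted}, $\|\cE\|_{L^1_2}\le CKm\|u\|_{L^1_2}+\|\cR\|_{L^1_2}$. For both operators, with $r=|v-w|$,
\[
T_w\omega(v)=\tfrac12M(r)\,(|w|^2-|v|^2)\le C\tilde N(r)\min(\jap v,\jap w).
\]
Indeed the middle term is nonpositive if $|w|\le|v|$, and otherwise we use $|w|^2-|v|^2\le r(2|v|+r)$. Moreover
\[
u_+(v)f(w)\le|u(v)|\,|g(w)|+|g(v)|\,|u(w)| .
\]
In each product we integrate first in the variable of $g$, using \eqref{balls} for $\tilde N$. This gives $\int u_+\cT_f\omega\le CKm\|u\|_{L^1_2}$, and Gronwall's lemma applies again.

\smallskip
(c) We may assume $\delta>0$. By \eqref{main} and \eqref{split},
\[
\|u(t)\|_{L^1}\le Y(t):=\delta+CK\int_0^tm\,\|u\|_{L^1_\kappa}.
\]
Let $C'$ denote constants depending on $K,\kappa,\alpha,A_0$. By \eqref{energy} and $u_+\le|g|$, for every $R>0$,
\[
\|u\|_{L^1_2}\le\delta+2\int u_+\jap v^2\le\delta+2R^2Y+C'e^{-\alpha R^\kappa/2}.
\]
Put $Z=\log(e+1/Y)$ and choose $R^\kappa=2Z/\alpha$. Then $\|u\|_{L^1_2}\le C'YZ^{2/\kappa}$, and by H\"older's inequality
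\[
\|u\|_{L^1_\kappa}\le\|u\|_{L^1}^{1-\kappa/2}\|u\|_{L^1_2}^{\kappa/2}\le C'YZ .
\]
Hence $\dot Y\le C'mYZ$, which implies $\dot Z\ge-C'mZ$. With $\vartheta=\exp(-C'\int_0^Tm)$ we get $e+1/Y(t)\ge\delta^{-\vartheta}$. This yields $Y(t)\le2\delta^\vartheta$ as soon as $\delta^{-\vartheta}\ge2e$.
\end{proof}

\begin{Cor}\label{cor:unique}
In each of the cases {\rm(a), (b), (c)}, if $g$ is a regular solution and $f_0=g_0$, then $f=g$ on $[0,T]$. Moreover \eqref{ren} is an equality, that is, the defect measure vanishes.
\end{Cor}

\begin{proof}
Only the last assertion needs a proof. By \eqref{split} applied to $\beta(g)$,
\[
\int\beta(g)\,\cT_g\psi\,dv=\int\psi\,\big[(S*g)\beta(g)+\cU_g\beta(g)\big]\,dv .
\]
We also have
\[
\int\psi\,\cU_g\beta(g)\,dv+\cD_\beta(\psi)=\int\psi\,\dot\beta(g)\,\cU_gg\,dv .
\]
For the Landau operator this is the chain rule. For the Boltzmann operator it is immediate with the kernel $\min(B,n)$, and it passes to the limit. The right-hand side of \eqref{ren} is therefore $\int\psi\dot\beta(g)Q(g,g)$, which equals the left-hand side by the equation for $g$.
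\end{proof}

\begin{remark}\label{rem:apply}
\rm
\begin{itemize}
\item[]
\item[i)] On $\T^3$, any solution such that $e^{\alpha|v|^2}g\in L^\infty(0,T;H^8(\T^3\times\R^3))$ for some $\alpha>0$ is regular and has the moment required in (c). Indeed its derivatives up to order four have Gaussian decay, it is Lipschitz in time with values in $L^1$ by \eqref{split}, and the required continuity follows by interpolation.
\item[ii)] Such solutions exist for all times when the datum is a sufficiently small, smooth and localized perturbation of a Maxwellian. See \cite{Guo} for the Landau equation, \cite{GS} for the non cut-off Boltzmann equation, and \cite{Guo2} for the Vlasov--Poisson--Landau system. For these data the renormalized solution is thus unique for all times. For the Landau equation with $\gamma<0$ and $W=0$, they exist for a short time for all smooth data whose derivatives have Gaussian decay, with no restriction on size or vacuum \cite{HST1}.
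\item[iii)] The Coulomb case falls under (a), where no energy inequality is needed. In (c) it cannot be omitted, as is shown by the homogeneous solutions with increasing energy of Wennberg \cite{We}. Exponential moments are used to close a logarithmic Gronwall inequality in \cite{FM} as well.
\end{itemize}
\end{remark}

\section{The grazing collision limit for the Coulomb interaction}

Theorem \ref{th:stab} sees the kernel only through $K$, so it can be applied along a grazing collision limit. We treat the screened Coulomb potential in the Born approximation, compare \cite{AV2}. After symmetrization and a change of units the kernel is
\begin{equation}\label{debye}
B_\var(r,\theta)=\frac1\ell\left[\frac r{(r^2s_\theta^2+\var^2)^2}+\frac r{(r^2c_\theta^2+\var^2)^2}\right],\qquad\ell=\log\frac1\var,\quad0<\var\le\frac12 .
\end{equation}
Here $\ell$ is the Coulomb logarithm. We denote by $Q_\var$ the corresponding operator. We denote by $Q_L$ the Landau operator with $\Psi(r)=2\pi/r$, whose momentum transfer is $M_L=16\pi r^{-3}$.

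\subsection{Uniform bounds on the kernel}
We take $s_\theta$ as the variable of integration and use
\[
2\int_0^{y_0}\frac{y^3\,dy}{(1+y^2)^2}=\log(1+y_0^2)-\frac{y_0^2}{1+y_0^2}
\]
with $y_0=r/(\sqrt2\,\var)$. This gives
\begin{multline}\label{Meps}
\frac{\ell\,r^3}{16\pi}(M_\var-M_L)=\frac12\log\Big(\var^2+\frac{r^2}2\Big)-\frac{r^2}{2(r^2+2\var^2)}\\
+\int_0^{1/\sqrt2}\frac{r^4s^3\,ds}{(r^2(1-s^2)+\var^2)^2}.
\end{multline}
The right-hand side converges as $\var\to0$, and its absolute value is at most $C(1+|\log r|)$. It is also bounded above by $C\log(2+r)$, so that $M_\var\le Cr^{-3}\log(2+r)$. Since $B_\var^*\le\sqrt2B_\var$, we deduce
\[
N_\var(r)\le Cr^{-2}(1+r)\log(2+r),\qquad G_\var(r)\le C\log(2+r).
\]

The function $r^3B_\var$ increases with $r$. Substituting $r=\lambda\rho$ in \eqref{S} shows that $G_\var$ increases too. Hence $S_\var$ is a nonnegative radial measure, which gives mass $4\pi G_\var(\rho)$ to the ball of radius $\rho$. By radial symmetry, a unit ball centred at $z_0$ has mass at most $C\jap{z_0}^{-2}G_\var(|z_0|+1)\le C$. Thus $Q_\var$ has growth $0$, with $K$ independent of $\var$.

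\subsection{Expansion of the operator}
For a function of $v$ put
\[
[g]_4=\sup_v\,\jap v^8\sum_{i\le4}|\nabla^ig|,\qquad P=g(v)g(v_*).
\]
At fixed $v+v_*$ and $r=|v-v_*|$, we regard $P$ as a function of the direction of $v-v_*$. We write $\Delta_\sigma$ for the Laplacian on this unit sphere. The derivatives of $P$ of orders one to four along great circles are bounded by
\begin{equation}\label{Pder}
C[g]_4^2\,r^2(1+r^2)\jap v^{-8}\jap{v_*}^{-8}.
\end{equation}
The factor $r^2$ for small $r$ comes from the fact that $P$ is even in $v-v_*$.

Define $P_\theta$ by
\[
\frac1{2\pi}\int_0^{2\pi}(g'g'_*-gg_*)\,d\phi=\frac{1-\cos\theta}2\,\Delta_\sigma P+P_\theta .
\]
In Taylor's formula along great circles, the terms of orders one and three have zero azimuthal mean. The term of order two has mean $\frac14\theta^2\Delta_\sigma P$. Averaging over circles preserves the uniform measure on the sphere, so \eqref{Pder} gives
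\begin{equation}\label{Ptheta}
\iint r^{-3}|P_\theta|\,dv\,dv_*\le C\theta^4[g]_4^2 .
\end{equation}
On the other hand, $(\nabla_v-\nabla_{v_*})\cdot a\,(\nabla_v-\nabla_{v_*})=4\Psi r^{-2}\Delta_\sigma$, whence $Q_L(g,g)=\frac12\int M_L\Delta_\sigma P\,dv_*$. Therefore
\[
\ell\,(Q_\var-Q_L)(g,g)=\int dv_*\Big[\frac\ell2(M_\var-M_L)\Delta_\sigma P+2\pi\int_0^{\pi/2}\ell B_\var\,P_\theta\sin\theta\,d\theta\Big].
\]
As $\var\to0$, $\ell B_\var$ increases to the Rutherford kernel $r^{-3}(s_\theta^{-4}+c_\theta^{-4})$. By \eqref{Meps}--\eqref{Ptheta} and dominated convergence,
\begin{equation}\label{expansion}
\ell\,\|(Q_\var-Q_L)(g,g)\|_{L^1_v}\le C[g]_4^2,\qquad
\ell\,(Q_\var-Q_L)(g,g)\longrightarrow Q_1(g)\quad\text{in }L^1_v .
\end{equation}
The limit $Q_1(g)$ has zero integral. It is a bounded quadratic function of $g$, hence continuous for the norm $[\,\cdot\,]_4$.

\subsection{Rate of convergence}
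We can now combine the stability estimate with this expansion.

\begin{Thm}\label{th:landau}
Let $\Omega=\T^3$ and $W\in L^1$. Let $g$ be a regular solution of \eqref{kinetic} with $Q=Q_L$, continuous on $[0,T]$ for the norm $\sup_x[\,\cdot\,]_4$. Let $f^\var$ be any renormalized solutions, with or without defect measure, for the kernels \eqref{debye}. Then
\begin{equation}\label{rate}
\sup_{t\le T}\|f^\var(t)-g(t)\|_{L^1}\le C\Big(\|f_0^\var-g_0\|_{L^1}+\frac1\ell\Big),
\end{equation}
where $C$ depends only on $g$, $W$ and $T$. If $f_0^\var=g_0$, then moreover
\begin{equation}\label{sharp}
\lim_{t\to0}\ \limsup_{\var\to0}\ \Big\|\frac\ell t\,\big(f^\var(t)-g(t)\big)-Q_1(g_0)\Big\|_{L^1}=0 .
\end{equation}
\end{Thm}

\begin{proof}
For the equation with $Q_\var$, the function $g$ is regular with residual $(Q_L-Q_\var)(g,g)$. So \eqref{rate} follows from Theorem \ref{th:stab}(a), Section 6.1 and \eqref{expansion}.

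Given $\delta>0$, choose $\xi\in C_c^\infty(\T^3\times\R^3)$ with $\int\xi=0$ and $\|\xi-Q_1(g_0)\|_{L^1}\le\delta$. The function $g+t\xi/\ell$ is regular, and its seminorm $m$ exceeds that of $g$ by at most $1$ when $\var$ is small. Its residual $\cR_\var$ satisfies
\[
\ell\,\cR_\var=\xi-\ell\,(Q_\var-Q_L)(g,g)+O(t)\qquad\text{in }L^1 .
\]
The last term collects the transport, force and collision terms containing $t\xi$. Its constant depends on $\xi$ but, by \eqref{split}, not on $\var$. Theorem \ref{th:stab}(a) and \eqref{expansion} give
\[
\limsup_{\var\to0}\|\ell\,(f^\var-g)(t)-t\xi\|_{L^1}\le C\int_0^t\|\xi-Q_1(g(s))\|_{L^1}\,ds+C_\xi t^2,
\]
with $C$ independent of $\xi$. We divide by $t$, let $t\to0$, and then let $\delta\to0$.
\end{proof}

\begin{remark}
\rm
By \eqref{sharp}, the rate $1/\ell$ is exact whenever $Q_1(g_0)\ne0$. For example, let $W=0$ and let $g_0(v)$ be the sum of two smooth bumps of small radius centred at $\pm e_1$. A local solution $g$ is provided by Remark \ref{rem:apply}. Near $v=e_2$ the datum vanishes, so $Q_1(g_0)$ reduces to the gain term of the Rutherford kernel, which is positive there.
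\end{remark}

\section{Conclusions}

We have shown that a renormalized inequality and the conservation of mass determine the solution whenever a regular one exists. For operators of positive growth we also used the energy inequality, and for hard potentials an exponential moment of the regular solution. In particular, under these conditions a defect measure cannot appear before the regular solution breaks down. The only quantitative information needed on the collisions is the estimate of Section 3. Its uniformity in the grazing collision limit gave the exact order of the Landau approximation for renormalized solutions.

The argument needs $m\in L^1(0,T)$ for one of the two functions compared. It does not decide whether the defect measure vanishes for arbitrary data of finite mass, energy and entropy.

\begin{thebibliography}{99}

\bibitem{ADVW} R. Alexandre, L. Desvillettes, C. Villani, B. Wennberg, Entropy dissipation and long-range interactions, \emph{Arch. Ration. Mech. Anal.} 152 (2000), 327--355.

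\bibitem{AMUXY} R. Alexandre, Y. Morimoto, S. Ukai, C.-J. Xu, T. Yang, Uniqueness of solutions for the non-cutoff Boltzmann equation with soft potential, \emph{Kinet. Relat. Models} 4 (2011), 919--934.

\bibitem{AV1} R. Alexandre, C. Villani, On the Boltzmann equation for long-range interactions, \emph{Comm. Pure Appl. Math.} 55 (2002), 30--70.

\bibitem{AV2} R. Alexandre, C. Villani, On the Landau approximation in plasma physics, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 21 (2004), 61--95.

\bibitem{DM} L. Desvillettes, C. Mouhot, Stability and uniqueness for the spatially homogeneous Boltzmann equation with long-range interactions, \emph{Arch. Ration. Mech. Anal.} 193 (2009), 227--253.

\bibitem{DL} R. J. DiPerna, P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, \emph{Ann. of Math.} 130 (1989), 321--366.

\bibitem{Fo} N. Fournier, Uniqueness of bounded solutions for the homogeneous Landau equation with a Coulomb potential, \emph{Comm. Math. Phys.} 299 (2010), 765--782.

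\bibitem{FM} N. Fournier, C. Mouhot, On the well-posedness of the spatially homogeneous Boltzmann equation with a moderate angular singularity, \emph{Comm. Math. Phys.} 289 (2009), 803--824.

\bibitem{GS} P. T. Gressman, R. M. Strain, Global classical solutions of the Boltzmann equation without angular cut-off, \emph{J. Amer. Math. Soc.} 24 (2011), 771--847.

\bibitem{Guo} Y. Guo, The Landau equation in a periodic box, \emph{Comm. Math. Phys.} 231 (2002), 391--434.

\bibitem{Guo2} Y. Guo, The Vlasov--Poisson--Landau system in a periodic box, \emph{J. Amer. Math. Soc.} 25 (2012), 759--812.

\bibitem{HY} L. He, X. Yang, Well-posedness and asymptotics of grazing collisions limit of Boltzmann equation with Coulomb interaction, \emph{SIAM J. Math. Anal.} 46 (2014), 4104--4165.

\bibitem{HZ} L.-B. He, Y.-L. Zhou, Boltzmann equation with cutoff Rutherford scattering cross section near Maxwellian, \emph{Arch. Ration. Mech. Anal.} 242 (2021).

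\bibitem{HST1} C. Henderson, S. Snelson, A. Tarfulea, Local existence, lower mass bounds, and a new continuation criterion for the Landau equation, \emph{J. Differential Equations} 266 (2019), 1536--1577.

\bibitem{HST2} C. Henderson, S. Snelson, A. Tarfulea, Local solutions of the Landau equation with rough, slowly decaying initial data, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 37 (2020), 1345--1377.

\bibitem{Kr} S. N. Kruzhkov, First order quasilinear equations in several independent variables, \emph{Math. USSR Sb.} 10 (1970), 217--243.

\bibitem{Lions} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications, I, II, \emph{J. Math. Kyoto Univ.} 34 (1994), 391--427, 429--461.

\bibitem{LN} Y.-L. Luo, J.-X. Nie, Global renormalized solutions for hard potential non-cutoff Boltzmann equation without defect measure, arXiv:2602.12511 (2026).

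\bibitem{OA} OpenAI, Nonuniqueness for the periodic hard-sphere Boltzmann equation, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{PTV} L. Pareschi, G. Toscani, C. Villani, Spectral methods for the non cut-off Boltzmann equation and numerical grazing collision limit, \emph{Numer. Math.} 93 (2003), 527--548.

\bibitem{Si} L. Silvestre, A new regularization mechanism for the Boltzmann equation without cut-off, \emph{Comm. Math. Phys.} 348 (2016), 69--100.

\bibitem{Ta} C. Tabary, Weak-strong uniqueness for the Landau equation by a relative entropy method, preprint (2025).

\bibitem{V96} C. Villani, On the Cauchy problem for Landau equation: sequential stability, global existence, \emph{Adv. Differential Equations} 1 (1996), 793--816.

\bibitem{We} B. Wennberg, An example of nonuniqueness for solutions to the homogeneous Boltzmann equation, \emph{J. Statist. Phys.} 95 (1999), 469--477.

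\end{thebibliography}

\end{document}
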